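\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
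\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{main}{Main Theorem}

\theoremstyle{remark}
\newtheorem{eg}[thm]{Example}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title[Tame and wild Cohen--Macaulay rings]{Tame and wild Cohen--Macaulay rings\\ of dimension at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the Cohen--Macaulay representation type of every complete
Cohen--Macaulay local $\C$-algebra with residue field $\C$ and dimension
at least four. Such a ring is wild as soon as its multiplicity is at
least three. The singular rings that are not wild are exactly the
hypersurfaces $g(x,y,z)+\sum w_i^2$ with $g$ of type $A$, $D$, $E$ or
$T_{pqr}$, infinite indices being allowed. The same list classifies the
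Gorenstein rings of dimension three that are not wild. Thus the
tame--wild dichotomy holds for all these rings, with no hypothesis of
homogeneity, reducedness or isolated singularity. We deduce the second
Brauer--Thrall conjecture for them, and determine those of bounded
Cohen--Macaulay type.
\end{abstract}

\maketitle

Two theorems on maximal Cohen--Macaulay (MCM) modules lie behind this work.

\begin{thmA}[Drozd--Greuel \cite{DG92,DG93}]
A reduced complex curve singularity has finite, tame or wild
Cohen--Macaulay type. It is wild unless it birationally dominates a
plane curve singularity of type $A_n$, $D_n$, $E_n$ or $T_{pq}$.
\end{thmA}

\begin{thmB}[Faenzi--Pons-Llopis \cite{FP}]
Over a reduced standard graded Cohen--Macaulay $\C$-algebra of dimension
at least four and multiplicity at least three, the category of graded
MCM modules is wild.
\end{thmB}

Both concern the question of when the MCM modules over a
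Cohen--Macaulay (CM) ring $R$ can be classified. One says that $R$ has
\emph{finite}, or \emph{countable}, CM type if it has finitely, or
countably, many indecomposable MCM modules. We call $R$ \emph{tame} if
it has uncountably many, but all of them occur as direct summands of
members of countably many one-parameter families. As in \cite{DGK}, we
call $R$ \emph{wild} if for every finitely generated $\C$-algebra there
is an exact $\C$-linear functor from its finite-dimensional modules to
MCM $R$-modules which preserves indecomposability and non-isomorphism.

For local rings of higher dimension the literature is mainly about
hypersurfaces. Those of finite and countable type are classified in
\cite{BGS,Kn}. Those of type $T_{pqr}$ are tame \cite{Ka,DGK,BD}, and
those of dimension at least two and multiplicity at least four are wild
\cite{Bo,CL}. Leuschke \cite{Le} showed that finite CM type in dimension
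$d\geq 2$ yields an endomorphism ring of global dimension $d$, and
pointed out that only two non-Gorenstein rings with $d\geq3$ were known
to which this applies. These are the threefolds of Auslander and Reiten
\cite{AR}, and there are no other standard graded ones \cite{EH}.

We prove the analogue of Theorem~A in all dimensions from four on.
Throughout, $k=\C$ and $(R,\m)$ is a complete CM local $k$-algebra with
residue field $k$, dimension $d$ and multiplicity $e$.

\begin{main}
Assume that $d\geq4$, or that $d=3$ and $R$ is Gorenstein. Then $R$ is
not wild if and only if it is regular or isomorphic to
$$k\ps{x,y,z,w_1,\dots,w_{d-2}}/(g(x,y,z)+w_1^2+\dots+w_{d-2}^2),$$
where $g$ is one of the following.
\begin{enumerate}
\item A simple singularity $A_n$, $D_n$, $E_6$, $E_7$ or $E_8$. Then $R$
has finite CM type.
\item $A_\infty=x^2+y^2$ or $D_\infty=x^2+y^2z$. Then $R$ has countably
infinite CM type.
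\item $T_{pqr}=x^p+y^q+z^r+\lambda xyz$, where
$2\leq p\leq q\leq r\leq\infty$, $q\geq3$ and
$\frac1p+\frac1q+\frac1r\leq1$. Then $R$ is tame.
\end{enumerate}
\end{main}

In (3), a power with infinite exponent is omitted. One takes $\lambda=1$
if the inequality is strict, and otherwise any $\lambda$ for which the
singularity is isolated. The modules over the listed rings are described
in the papers cited above. What is proved here is that every other ring
is wild.

Section~\ref{sec:crit} gives a criterion for wildness. Roughly, it asks
for a two-parameter family of MCM modules whose parameters appear as
eigenvalues of natural operators on some functor. The members of the
family need not be indecomposable, and one need not know the maps between
them. We use the language of generic modules and definable subspaces
from \cite{CB}. A first application sharpens a theorem of Huneke and
Leuschke \cite{HL}: a singular locus of dimension at least two makes $R$
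wild, and not only of uncountable type.

Section~\ref{sec:mult} treats $e\geq3$. The family is built from the
syzygies of a moving curve. Syzygies of moving subschemes are the tool of
\cite{EH,FP} in the graded case, and curves meeting an exceptional divisor
are used to build modules over surfaces in \cite{AV,FR}. We have no
grading, and the tangent cone need not be CM. Instead we show that the
module attached to a curve, once moved to the normalized blowup of $\m$,
has small depth at a point where the curve meets the exceptional divisor.
This recovers the parameters. Section~\ref{sec:hyp} deals with
hypersurfaces. Section~\ref{sec:bt} completes the proof, draws
consequences, and describes what is left open in dimension three.

\section{A criterion for wildness}\label{sec:crit}

The letter $S$ denotes the coordinate ring of a smooth irreducible affine
variety. A statement holds \emph{for general $L$} if it holds for all
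$S$-modules $L$ of finite length supported in some fixed dense open subset
of $\Spec S$. We put $L^\vee=\Hom_k(L,k)$.

Let $A$ be an $\m$-adically complete Noetherian $R$-algebra with $A/\m A$
finitely generated over $k$. Write $A_S$ for the $\m$-adic completion of
$A\otimes_kS$. It is Noetherian and flat over $A$ and $S$, and
$A_S\otimes_SL=A\otimes_kL$. To \emph{shrink} $S$ is to invert a nonzero
element and extend scalars accordingly. A \emph{family} of MCM modules
over $S$ is a finitely generated $R_S$-module $\cX$ such that
$\cX\otimes_SL$ is MCM for general $L$.

\begin{lemma}\label{basechange}
Let $\cM$ be a finitely generated $A_S$-module. For general $L$ the
following hold.
\begin{enumerate}
\item $\Tor^S_i(\cM,L)=0$ for $i>0$.
\item The kernel, image and cokernel of a given map of finitely generated
$A_S$-modules commute with $-\otimes_SL$.
\item For a given $x\in A$, so does the quotient of $\cM$ by its
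$x$-power torsion.
\item For a given $i$, there is a natural isomorphism
$$\Ext^i_A(\cM\otimes_SL,A)\cong\Ext^i_{A_S}(\cM,A_S)\otimes_SL^\vee.$$
\end{enumerate}
\end{lemma}

\begin{proof}
By generic freeness for $\gr_\m\cM$, all the modules $\cM/\m^n\cM$ are flat
over one dense open subset of $\Spec S$. Let $L$ be supported there, with
a resolution $P_\bullet$ by finite free modules. For $i>0$, a cycle of
$\cM\otimes P_i$ is a boundary modulo every power of $\m$. By Artin--Rees,
$\Tor_i^S(\cM,L)=\m\Tor_i^S(\cM,L)$, which gives (1). Now (2) follows by
applying (1) to the image and cokernel, and (3) by applying (2) to
multiplication by $x$ on the quotient. If $\cF$ is a free resolution of
$\cM$, then $\cF\otimes_SL$ is an $A$-free resolution of $\cM\otimes_SL$,
and its dual is $\Hom_{A_S}(\cF,A_S)\otimes_SL^\vee$. So (4) follows from
(2).
\end{proof}

\begin{defn}
Let $\Lambda$ be a finitely generated commutative algebra over some
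$R/\m^j$. An \emph{admissible functor} $\Phi$ consists of covariant
$R_S$-linear functors $\Phi_S$, one for each $S$, from finitely generated
$R_S$-modules to finitely generated $\Lambda\otimes_kS$-modules, together
with isomorphisms
$$\Phi_k(\cX\otimes_SL)\cong\Phi_S(\cX)\otimes_SL$$
for each $\cX$ and general $L$, natural in $\cX$ and $L$. We write $\Phi$
for $\Phi_k$.
\end{defn}

By Lemma~\ref{basechange}, a covariant functor composed of the operations
listed there, direct sums and extensions of scalars is admissible if its
values are $\Lambda$-modules. One case will be used often. Given a matrix
$\mathbf A$ over $\Lambda$, put, for every $\Lambda$-module $G$,
$$D(G)=\{g\in G^p:\ \mathbf A(g,g')=0\text{ for some }g'\in G^q\}.$$
Such subspaces are called \emph{definable}. They are preserved by
$\Lambda$-linear maps, and are closed under sums, intersections,
projections and composition of relations. If $\Phi$ is admissible and
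$D_0\subseteq D_1$ are definable, then $(D_1/D_0)\circ\Phi$ is admissible.

The next lemma produces indecomposable modules by a trace argument. It
uses characteristic zero.

\begin{lemma}\label{trace}
Let $\cX$ be a family of MCM modules over $S=k[a,b]$ and put
$F(L)=\cX\otimes_SL$. Let $\Psi$ be an admissible functor. Assume, for
general $L,L'\neq0$, that $0<\dim_k\Psi F(L)<\infty$ and that $\Psi(f)$ is
$S$-linear for every $R$-linear map $f\colon F(L)\to F(L')$. Then $R$ is
wild.
\end{lemma}

\begin{proof}
Put $\cE=\End_{R_S}(\cX)$, $H_1=\Psi_S(\cX)$ and $H_2=\cX/\m\cX$. For some
$j$, the finite $S$-algebra $\bar\cE=\cE/\m^j\cE$ acts on $H_1$ and $H_2$.
Let $\n\subseteq\bar\cE$ be the preimage of the radical of its generic
fibre. Over a dense open set, $\n$ is nilpotent, $\bar\cE/\n$ is a free and
separable $S$-algebra, and all the quotients $\n^iH_\kappa/\n^{i+1}H_\kappa$
($\kappa=1,2$) are free of finite rank. Choose a point of this set such
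that, on modules $L$ supported there, the hypotheses hold, $F$ is exact,
$\Psi F(L)=H_1\otimes_SL$, and
\begin{equation}\label{endbc}
\Hom_{R_S}(\cX,F(L))=\cE\otimes_SL.
\end{equation}
Take this point as origin and put $\hat S=k\ps{a,b}$. From now on we extend
scalars to $R\ps{a,b}$ without changing notation, and $L$ is an
$\hat S$-module of finite length.

Now $\bar\cE/\n$ is a product of matrix algebras over $\hat S$. Choose a
primitive idempotent $\varepsilon\in\cE$ with $\varepsilon H_1\neq0$. Then
$\varepsilon\bar\cE\varepsilon=\hat S\varepsilon+\varepsilon\n\varepsilon$.
Choose bases of the free modules $\varepsilon H_\kappa$ adapted to the
filtrations $\varepsilon\n^iH_\kappa$. Each element of
$\varepsilon\cE\varepsilon$ then acts on both by triangular matrices, all
of whose diagonal entries equal one and the same element of $\hat S$.

The functor $\varepsilon F$ is exact and has MCM values. An isomorphism
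$\varepsilon F(L)\cong\varepsilon F(L')$ gives an $\hat S$-linear
isomorphism $\varepsilon H_1\otimes L\cong\varepsilon H_1\otimes L'$, so
$L\cong L'$ by Krull--Schmidt.

Let $L$ be indecomposable and let $f$ be an idempotent $R$-endomorphism of
$\varepsilon F(L)$. Choose $n$ so that $L$ is a module over the Gorenstein
ring $S_n=\hat S/(a^n,b^n)$, and choose $\lambda\colon S_n\to k$ linear and
nonzero on the socle. View $\End_k(L)=L\otimes_kL^\vee$ as an $S_n$-module
through the first factor. Define
$$\iota\colon S_n\to\End_k(L),\qquad \pi\colon\End_k(L)\to S_n$$
by letting $\iota(\sigma)$ be multiplication by $\sigma$ and requiring
$\lambda(\sigma\pi(g))=\tr(\sigma g)$ for all $\sigma\in S_n$. Both maps are
linear for the action on either factor of $L\otimes L^\vee$, and the action
on the second factor commutes with $f\otimes1$. Hence
$$\varepsilon F(\pi)\circ(f\otimes1_{L^\vee})\circ\varepsilon F(\iota)$$
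is an $S$-linear endomorphism of $\varepsilon F(S_n)$. By \eqref{endbc} it
is induced by some $\phi\in\varepsilon\cE\varepsilon$. Let $\sigma$ be the
diagonal entry of $\phi$.

Applying $\Psi$ or $-\otimes_Rk$ to $f$ gives an idempotent on
$\varepsilon H_\kappa\otimes L$, that is, a matrix $(f^\kappa_{\mu\nu})$
over $\End_k(L)$. By naturality $\phi$ acts on
$\varepsilon H_\kappa\otimes S_n$ by the matrix $(\pi(f^\kappa_{\mu\nu}))$.
Apply $\lambda$: for $\kappa=1,2$, the matrix $(\tr f^\kappa_{\mu\nu})$ is
triangular with constant diagonal $\lambda(\sigma)$. The $f^1_{\mu\nu}$ lie
in the local ring $\End_S(L)$, whose residue map is $\tr/\dim L$. So
$(\tr f^1_{\mu\nu})/\dim L$ is idempotent, and $\lambda(\sigma)$ is $0$ or
$\dim L$. Then the case $\kappa=2$ shows that the trace of the idempotent
$f\otimes_Rk$ is either zero or the dimension of the space on which it
acts. By Nakayama's lemma, $f=0$ or $f=1$.

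Thus $\varepsilon F$ preserves indecomposability and non-isomorphism. Since
the category of $k\ps{a,b}$-modules of finite length is wild \cite{Dr}, so
is $R$.
\end{proof}

In practice one finds the parameters only as eigenvalues. Put $K=k(s,t)$.

\begin{defn}
Let $G$ be a $\Lambda\otimes_kK$-module of finite $K$-dimension and let
$E=\End_\Lambda(G)$. Note that $K$ acts through $E$, but elements of $E$
need not be $K$-linear. We say that $G$ \emph{detects the parameters} if
some subquotient $H$ of the $E$-module $G$ carries commuting $E$-linear
operators $u,v$ such that $uh=sh$ and $vh=th$ for some nonzero $h\in H$.
\end{defn}

\begin{lemma}\label{detect}
Let $G$ and $E$ be as above.
\begin{enumerate}
\item Every $E$-submodule of $G^p$ is definable.
\item If a $\Lambda\otimes K$-direct summand of $G$ detects the parameters,
so does $G$.
\item Suppose that an $E$-subquotient $G'$ of $G$ carries an action of a
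commutative algebra $\Lambda'$ commuting with $E$. If $G'$ detects the
parameters over $\Lambda'$, then $G$ does so over $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is standard \cite{CB}; we recall the proof. Definable subspaces are
$K$-subspaces, so there is a smallest one, $D$, containing a given
$g\in G^p$. Let $g'\in D$. The conditions that a map $G\to G$ be
$\Lambda$-linear and send $g$ to $g'$ are $K$-linear equations in its
values. By the choice of $D$, every finite subsystem is solvable. So the
whole system is solvable and $D=Eg$. Every $E$-submodule is a finite sum of
such subspaces.

For (2), let $\varepsilon\in E$ be the projection onto the summand, and let
$D_1/D_0$ be the given $\varepsilon E\varepsilon$-subquotient of
$\varepsilon G$. Let $H$ be the quotient of $ED_1$ by
$\{g\in ED_1:\varepsilon Eg\subseteq D_0\}$. Then $\varepsilon H=D_1/D_0$
generates $H$, and no nonzero submodule of $H$ is killed by $\varepsilon$.
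It follows that $\sum e_ih_i\mapsto\sum e_iu(h_i)$, for $e_i\in E$ and
$h_i\in\varepsilon H$, is a well-defined $E$-linear extension of $u$. The
same holds for $v$, and the extensions commute. Part (3) is immediate, since
$E$ acts on $G'$ through $\End_{\Lambda'}(G')$.
\end{proof}

\begin{prop}\label{criterion}
Let $\cX$ be a family of MCM modules over an open subset $\Spec S$ of the
$(s,t)$-plane, and let $\Phi$ be admissible. If $G=\Phi_S(\cX)\otimes_SK$ has
finite $K$-dimension and detects the parameters, then $R$ is wild.
\end{prop}

\begin{proof}
We construct a second family, to which Lemma~\ref{trace} applies. By
Lemma~\ref{detect}(1), we have $H=(D_1/D_0)(G)$ with $D_0\subseteq D_1$
definable, and the graphs of $u$ and $v$ are definable. Over a dense open
subset of $\Spec S$, the module $\cH=(D_1/D_0)(\Phi_S\cX)$ is free of finite
rank, the same formulas define commuting operators $u,v$ on it, and all of
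this commutes with $-\otimes_SL$. Put $\xi=u-s$ and $\eta=v-t$. Over a
smaller open set, $\cH=\cH'\oplus\cH''$, where $\xi$ and $\eta$ are
nilpotent on $\cH'\neq0$ and $(\xi,\eta)\cH''=\cH''$.

Let $\xi^\alpha\eta^\beta$ be a monomial of largest degree $h=\alpha+\beta$
that is nonzero on $\cH'$. Choose a point of our open set at which it is
nonzero on the fibre of $\cH'$. Subtracting the same constants from $s,t$ and
$u,v$, we take this point to be the origin. Put $l=2h+2$, and for $j=0,1,2$
put $i_j=j(h+1)$ and $\mu_j=s^{i_j}t^{l-i_j}$. Let $S'=k[a,b]$, and let
$\cL$ be the quotient of $S'[s,t]$ by $(s,t)^{l+1}$, the monomials of degree
$l$ other than the $\mu_j$, and the two elements $\mu_1-a\mu_0$ and
$\mu_2-b\mu_0$. It is finite and free over $S'$. The completion $\cX'$ of
$\cX\otimes_S\cL$ is a family of MCM modules over $S'$.

Let $L'$ be an $S'$-module of finite length and $L=\cL\otimes_{S'}L'$, so that
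$\cX'\otimes_{S'}L'=\cX\otimes_SL$. The subspace of $\cH\otimes L$ killed by
$(u,v)^{l+h+1}$ is $\cH'\otimes L$. On it consider
$$g_j=\binom{\alpha+i_j}{\alpha}^{-1}\binom{\beta+l-i_j}{\beta}^{-1}
u^{\alpha+i_j}v^{\beta+l-i_j}.$$
Expand this using $u=s+\xi$ and $v=t+\eta$. A term involving
$\xi^{\alpha'}\eta^{\beta'}$ vanishes unless $\alpha'+\beta'=h$. In that case
its exponent of $s$ is $i_j+\alpha-\alpha'$, which is one of $i_0,i_1,i_2$
only if $\alpha'=\alpha$. Thus $g_j=\xi^\alpha\eta^\beta\mu_j$. In
particular
$$g_1=ag_0,\qquad g_2=bg_0,\qquad g_0\neq0\ \text{ if }L'\neq0.$$
The space $g_0(\cH'\otimes L)$ is a quotient of definable subspaces of
$\Phi(\cX'\otimes L')$, with formulas independent of $L'$. So it is the value
of an admissible functor $\Psi$. An $R$-linear map between two modules
$\cX'\otimes L'$ induces a map commuting with $g_0,g_1,g_2$, which is
therefore $S'$-linear on the image of $g_0$. Lemma~\ref{trace} applies.
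\end{proof}

\begin{cor}\label{singlocus}
If the singular locus of $R$ has dimension at least two, then $R$ is wild.
\end{cor}

\begin{proof}
Choose $\p$ with $\dim R/\p=2$ and $R_\p$ not regular. Let $x,y\in\m$ be
parameters for $R/\p$. The normalization $D$ of $R/\p$ is finite and free over
$T=k\ps{x,y}$. Let $P_\bullet$ be the tensor product over $R$ of $D$ with its
minimal free resolution. This is a complex of finite free $T$-modules. Its
homology $\Tor^R_{d+1}(D,D)$ has positive rank, because $D_\p$ is the residue
field of $R_\p$. Clearing denominators gives chain maps
$T[d+1]\to P_\bullet\to T[d+1]$ whose composite is some nonzero $c\in T$.

Take $n>\ord c$. Put $S=k[s,t]$, $g=(xy)^{2n}$ and
$$O=S\ps{x,y}/(x^{3n}-sg,\ y^{3n}-tg).$$
The associated graded ring of $O$ is $S[x,y]/(x^{3n},y^{3n})$. So $O$ is finite
and free over $S$, and $cg\neq0$ in $O$. Let $\cX$ be a $d$th syzygy over $R_S$
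of $\cN=D\otimes_TO$; it is a family of MCM modules. Let
$\Phi=\Tor_1^R(-,D)\otimes_RR/\m^j$, where $\m^j\cN=0$. Then
$\Phi_S(\cX)=H_{d+1}(P_\bullet\otimes_TO)$. Multiplication by $c$ on
$O\otimes K$ factors through $G=\Phi_S(\cX)\otimes K$, so $gG\neq0$. Since
$x^{3n}=sg$ and $y^{3n}=tg$ on $G$, every $R$-endomorphism of $G$ commutes with
$s$ and $t$ on $gG$. Now apply Proposition~\ref{criterion}.
\end{proof}

\section{Multiplicity at least three}\label{sec:mult}

Until Theorem~\ref{mult}, $R$ is a normal domain of dimension $d\geq3$ with
canonical module $\omega$. We write $M^*=\Hom_R(M,R)$, and $\ell$ for length.
If $B$ is a ring between $R$ and its quotient field, $BM^*$ denotes
$B\otimes_RM^*$ modulo torsion.

Fix a minimal reduction $(x_1,\dots,x_{d-1},x)$ of $\m$ and put $T_i=x_i/x$. Let
$A'$ be the normalization of $R[T]=R[T_1,\dots,T_{d-1}]$. It is finite over
$R[T]$ and contains $R[\m/x]$. Thus $\m A'=xA'$, and $A'/xA'$ is finite over the
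polynomial ring $R[T]/\m R[T]=k[T]$. As $A'$ is regular in codimension one,
there is a nonzero $g\in k[T]$ such that $A'$ is regular and $A'\omega^*$ is
invertible at every point of $V(x)\setminus V(g)$.

Let $c\in k^{d-1}$ with $g(c)\neq0$. Put
$$z_i=T_i-c_i,\qquad y_i=xz_i,\qquad C=R/(y),\qquad C'=A'/(z).$$
Since $C=R[T]/(z)$, the ring $C'$ is finite over $C$. Let $B$ be the
semilocalization of $A'$ at the maximal ideals containing $(z)$. These contain
$x$, and we call them the \emph{points over $c$}. The ring $B$ is regular, its
maximal ideals have height $d$ by the dimension formula, and
$z_1,\dots,z_{d-1},x$ is a regular sequence. So $C$ and $C'=B/(z)$ are
one-dimensional CM rings, with
$$C\subseteq C'\subseteq Q:=C[1/x],\qquad \ell(C'/xC')=\ell(C/xC)=e.$$
The ring $B[1/x]$ is a regular localization of $R$, so MCM modules become
projective over it. Since $k$ is infinite, some $f_0\in\omega^*$ generates
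$B\omega^*$.

For an MCM module $M$, the Koszul complex on $y$ identifies
$\Ext_R^{d-1}(C,M)$ with $M/yM$, and restriction embeds $\Ext_R^{d-1}(C',M)$ in
this module. In particular
$$\omega':=\Ext_R^{d-1}(C',\omega)\subseteq\bar\omega:=\omega/y\omega,$$
and by duality the quotient has length $\delta:=\ell(C'/C)$. Each
$f\in B\omega^*$ induces a $Q$-linear map $\bar\omega[1/x]\to Q$. For $f=f_0$
this map is bijective.

Let $F_\bullet$ be the minimal $R$-free resolution of $C'$, with syzygies
$\Omega^iC'$. Choose minimal $R$-module generators $\xi_1,\dots,\xi_a$ of
$\omega'=\Ext^1_R(\Omega^{d-2}C',\omega)$. They define an extension $X_c$ of
$\Omega^{d-2}C'$ by $\omega^a$, and hence an exact sequence
\begin{equation}\label{Xc}
0\to\omega^a\to X_c\to F_{d-3}\to\cdots\to F_0\to C'\to0.
\end{equation}
By construction $\Ext^i_R(X_c,\omega)=0$ for $i>0$, so $X_c$ is MCM. The image
of $X_c^*$ in $(\omega^*)^a$ is
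\begin{equation}\label{relations}
\Bigl\{(f_1,\dots,f_a):\ \sum_j f_j(\xi_j)=0\Bigr\}.
\end{equation}

\begin{lemma}\label{key}
Let $V$ be $BX_c^*$ or its double $B$-dual. Assume that $V$ has depth at least
three at every point over $c$. Then there is $\phi\in(B\omega^*)^a$ such that
$\sum\phi_j(\xi_j)=x^2$ and each $z_i\phi$ lies in the image of $V$.
\end{lemma}

\begin{proof}
Dualize \eqref{Xc} and extend scalars to $B[1/x]$. Since $F_\bullet$ is minimal
and $\m B=xB$, the result contains the subcomplex
$$D^\bullet\colon\quad BF_0^*\to xBF_1^*\to\cdots\to x^{d-3}BF_{d-3}^*
\to x^{d-3}V\to x^{d-3}(B\omega^*)^a,$$
in degrees $0,\dots,d-1$. All terms except possibly $D^{d-2}$ are free, and $V$
has projective dimension at most $d-3$. In particular $D^0$ and $D^1$ are free.
If $d\geq4$, then $\Tor^B_{d-3}(C',V)$ embeds in a free $C'$-module and is
killed by a power of $x$, so it is zero. Thus in all cases
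$\Tor^B_{i-1}(C',D^i)=0$ for $i\geq2$.

Let $K_\bullet$ be the Koszul complex on $z$, a $B$-free resolution of $C'$. The
vanishing just proved gives $H^1(K_\bullet\otimes D^{\geq2})=0$. So the map
$$H^0(K_\bullet\otimes D^\bullet)\to\ker(C'\otimes D^0\to C'\otimes D^1)$$
is onto. The augmentation $F_0\to C'$ lies in this kernel, since it does after
inverting $x$ and $C'\otimes D^1$ has no $x$-torsion. Lift it to a cycle, that
is, to a chain map $\Hom_B(K_\bullet,B)\to D^\bullet$. Write $x^{d-3}\phi$ for
the image of the basis element in degree $d-1$. The product of that basis
element with $z_i$ is a coboundary, so $z_i\phi$ is in the image of $V$.

After $x$ is inverted, our chain map is dual to a comparison of two projective
resolutions of $Q$. So it induces the identity on
$\Ext^{d-1}_{B[1/x]}(Q,B[1/x])$, which we have identified with $Q$ by means of
the Koszul complex on $y=xz$. Under that identification the basis element has
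class $x^{d-1}$, and $x^{d-3}\phi$ has class $\pm x^{d-3}\sum\phi_j(\xi_j)$.
Changing the sign of $\phi$ if necessary finishes the proof.
\end{proof}

Write $\phi_j=b_jf_0$ with $b_j\in B$, and put $\zeta=\sum b_j\xi_j\in\omega'$.
Then $f_0(\zeta)=x^2$.

\begin{lemma}\label{numerical}
Assume the hypothesis of Lemma~\ref{key}, and that $e\geq3$. Then $R$ is not
Gorenstein, $\m C=xC'$, and $\omega'=C'\zeta$. Moreover
$\ell(C/f(\bar\omega))=2$ for every $f\in\omega^*$ that generates $B\omega^*$.
\end{lemma}

\begin{proof}
Suppose that $R$ is Gorenstein, and take $\omega=R$ and $f_0=1$. As the $\xi_j$
are minimal generators, the module \eqref{relations} lies in $\m R^a$. So the
image of $V$ lies in $xB^a$. Since $z_1$ is regular modulo $x$, we get
$\phi\in xB^a$, and hence $x\in\omega'$. Thus $xC'\subseteq C$, so $\m C=xC'$ and
$\m^2C=x\m C$. The Gorenstein ring $C/xC$ then has a maximal ideal of square
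zero, which forces $e\leq2$.

So $R$ is not Gorenstein. Let $f$ generate $B\omega^*$. Then
$f(\omega')=f_0(\omega')\supseteq x^2C'$. Also $\delta\geq e-1$, because the
image of $C$ in $C'/xC'$ is $k$. Therefore
$$\ell(C/f(\bar\omega))=\ell(C'/f(\omega'))-2\delta\leq2e-2\delta\leq2.$$
The left side is not $0$, as $C$ is not Gorenstein. It is not $1$, since
$\End(\bar\omega)=C$, whereas $\End(\m C)\neq C$ when $C$ is not regular. So both
inequalities are equalities. The first gives $\omega'=C'\zeta$. The second gives
$xC'\subseteq C$, that is, $\m C=xC'$.
\end{proof}

The remaining case is excluded, for $d\geq4$, by the geometry of the tangent
cone. It would contain too many divisors of degree at most two.

\begin{prop}\label{depth}
If $d\geq4$ and $e\geq3$, then $BX_c^*$ has depth at most two at some point over
$c$.
\end{prop}

\begin{proof}
Suppose not, and apply the two lemmas with $V=BX_c^*$.

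Let $\n$ be a point over $c$. Let $\fb\subseteq B_\n$ be generated by $x$ and by
those functions $f/f_0$, $f\in\omega^*$, that vanish at $\n$. We claim that
$B_\n/\fb$ has finite length. Consider the $B_\n$-linear map
$$\theta\colon B_\n^a\to(B_\n/\fb)\otimes_k(\omega'/\n\omega')$$
sending the $j$th basis vector to $1\otimes\xi_j$. Each $f/f_0$ is congruent
modulo $\fb$ to its value at $\n$. So for $(f_j)$ in the module
\eqref{relations} we have $\theta((f_j/f_0))=1\otimes\sum(f_j/f_0)\xi_j=0$. By
Lemma~\ref{key}, it follows that $z_i\theta(b)=0$ for all $i$, where $b=(b_j)$.
But $\theta(b)$ reduces modulo $\n$ to the class of $\zeta$, which is nonzero.
Hence $\theta(b)$ is part of a basis of a free $B_\n/\fb$-module, and
$(z,x)\subseteq\fb$. This proves the claim.

Let $\Sigma=\Proj\gr_\m R$. It has pure dimension $n=d-1$ and degree $e$. Each of
its components is finite over $\mathbb P^{d-1}$ and so contains a point over $c$.
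Since $\m C=xC'$, the ring $R[\m/x]$ maps onto $C'=A'/(z)$. By Nakayama's lemma
it agrees with $A'$ near the points over $c$. Choose an open neighbourhood of
these points in $\Spec R[\m/x]$ which is regular and on which $f_0$ generates
$A'\omega^*$. Let $\Sigma^\circ$ be its intersection with $\Sigma$, a dense open
CM subscheme. The restrictions of the $f/f_0$ to $\Sigma^\circ$ form a
finite-dimensional vector space $W$ containing $1$. By the claim, the map to
projective space defined by $W$ is generically finite on every component.

Let $w=f/f_0$ be general in $W$. It is nonzero at the points over $c$, so $f$
generates $B\omega^*$. By Lemma~\ref{numerical}, the $(d-1)$-dimensional ring
$R/f(\omega)$ has multiplicity at most $\ell(C/f(\bar\omega))=2$. Also $w$ is a
nonzerodivisor on $\Sigma^\circ$. So near $\Sigma^\circ$ the function $f/f_0$
defines the strict transform of $\Spec R/f(\omega)$. The zero scheme of $w$ on
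$\Sigma^\circ$ is therefore open in $\Proj\gr_\m(R/f(\omega))$, and its closure
has degree at most two as an $(n-1)$-cycle.

Let $\Sigma_i$ be the reduced components of $\Sigma$, with degrees $e_i$ and
multiplicities $m_i$. On the closure of the graph of the map defined by $W$ on
$\Sigma_i$, let $H$ and $M$ be the pullbacks of the two hyperplane classes. Put
$d_i=M\cdot H^{n-1}$. A general member of a base-point-free system has no
component in a given proper closed subset. So the degree bound, together with
\cite[Lemma~1.7.2]{Fu}, gives $\sum m_id_i\leq2$. Since $M$ and $H$ are nef and
$M^n\geq1$, the inequality of Hodge type \cite[Theorem~1.6.1]{La} gives
$$d_i^{\,n}\geq(M^n)(H^n)^{n-1}\geq e_i^{\,n-1}.$$
As $d_i\leq2$ and $n\geq3$, this forces $e_i\leq d_i$. Hence
$e=\sum m_ie_i\leq2$, a contradiction.
\end{proof}

We now drop the assumption that $R$ is normal.

\begin{thm}\label{mult}
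Assume that $e\geq3$.
\begin{enumerate}
\item If $d\geq4$, then $R$ is wild.
\item If $d=3$ and $R$ is not wild, then $R$ is normal, is not Gorenstein, has
minimal multiplicity, and has an ideal $I\cong\omega$ such that $R/I$ has
multiplicity at most two.
\end{enumerate}
\end{thm}

\begin{proof}
By Corollary~\ref{singlocus} and Serre's criterion we may assume that $R$ is
normal. If $d=3$, suppose also that the conclusion of (2) fails. We show that $R$
is wild.

The modules $X_c$ form a family. Indeed, let $S$ be the coordinate ring of the
space of parameters $c$. Regard $A'$ as a finite $R\otimes S$-module by letting
the coordinates act as the $T_i$, and let $\cC$ be its completion. Its fibre at
$c$ is $C'$. Build the first $d+1$ terms of a free $R_S$-resolution of $\cC$, at
each step shrinking $S$ so that the syzygy modulo $\m$ is $S$-free and then
lifting a basis. Choose generators of
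$\Ext^{d-1}_{R_S}(\cC,\omega\otimes_RR_S)$ in the same way, and form the
extension $\cX$ as in \eqref{Xc}. By Lemma~\ref{basechange}, its general fibre is
$X_c$.

Let $A$ be the $x$-adic completion of $A'[1/g]$, a regular ring. For an
$R$-module $X$, let $V(X)$ be $A\otimes_RX^*$ modulo $x$-power torsion if
$d\geq4$, and the double $A$-dual of this module if $d=3$. Put
$$\Phi(X)=\bigl(\Ext_A^{d-2}(V(X),A)\oplus\Ext_A^{d-1}(V(X),A)\bigr)
\otimes_AA/xA.$$
This is an admissible functor. Let $Z_c\subseteq\Spec k[T]$ be the image of the
support of $\Phi(X_c)$. The module $V(X_c)$ is torsion-free, since it is
projective after inverting $x$, and it is reflexive if $d=3$. By the
Auslander--Buchsbaum formula, $\dim Z_c\leq1$, and $Z_c$ is finite if $d=3$.

On the other hand, $V(X_c)$ has depth one or two at some point over $c$. For
$d\geq4$ this is Proposition~\ref{depth}. For $d=3$, Lemma~\ref{numerical} would
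otherwise give the conclusion of (2), with $I=f_0(\omega)$; minimal multiplicity
follows from $\m^2C=x\m C$. So $c\in Z_c$.

A general plane through $c$ meets $Z_c$ in a finite set. (If $d=3$, the plane is
the whole space.) For general $c$ the $Z_c$ are the fibres of a constructible
set, obtained from the support of $\Phi_S(\cX)$. Hence if $\Pi$ is a general
plane, then $Z_c\cap\Pi$ is finite for general $c\in\Pi$. Restrict $\cX$ to
$\Pi$, and replace $\Phi$ by $\Phi\otimes_{k[T]}k[\Pi]$. Let $s,t$ be coordinates
on the parameter plane $\Pi$, and let $u,v\in k[\Pi]$ be the same coordinates
acting through $k[T]$. For general $c\in\Pi$, the new $\Phi(X_c)$ is
finite-dimensional and has $c$ in its support over $k[u,v]$. So the generic fibre
$G$ is finite-dimensional and $G\neq(u-s,v-t)G$. Then $u$ and $v$ have a common
eigenvector with eigenvalues $s$ and $t$, and Proposition~\ref{criterion}
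applies.
\end{proof}

\section{Hypersurfaces}\label{sec:hyp}

A CM local ring of multiplicity at most two is a hypersurface, so it remains to
treat these. Put $J=(u^2,uv^2,v^3)\subseteq k[u,v]$. Drozd \cite{Dr} proved that
$\Lambda_0=k[u,v]/J$ is wild, and we need the following form of that fact.

\begin{lemma}\label{drozd}
Some $\Lambda_0\otimes K$-module $L_0$ of finite $K$-dimension detects the
parameters.
\end{lemma}

\begin{proof}
Let $\ell_1,\dots,\ell_5\subseteq K^2$ be the lines through $(1,0)$, $(0,1)$,
$(1,1)$, $(1,s)$ and $(1,t)$. Let $Z=(K^2)^5$, and let $\theta$ send each copy of
$K^2$ identically to the next, and the last to zero. Let $Z_{2j}$ be the sum of
the first $j$ copies, and $Z_{2j-1}=Z_{2j-2}\oplus\ell_j$. Choose a basis
$z_1,\dots,z_{10}$ adapted to this flag. Let $M$ be a $K$-space with a nilpotent
operator $\nu$ having ten Jordan blocks, the $i$th of size $22-2i$ and ending in
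$z_i'\mapsto z_i\mapsto0$. Extend $z_i\mapsto z_i'$ linearly, and put
$W=\{z'+\theta z:z\in Z\}\subseteq\ker\nu^2$. Define $L_0$ as the quotient of
$\Lambda_0\otimes_kM$ by the relations
$$uv\,m=v^2\,\nu m\quad(m\in M),\qquad u\,w=v\,\nu w\quad(w\in W).$$
Since $\nu^2W=0$, the multiples of the second relations by $u$ and $v$ follow
from the first. So $v^2\colon M\to L_0$ is injective.

A $\Lambda_0$-endomorphism of $L_0$ induces a $k$-linear map $f$ on
$M=L_0/(u,v)L_0$. It commutes with $\nu$, by the first relations. It preserves
$W=\{m:um-v\nu m\in(u,v)^2L_0\}$. Hence it preserves
$$Z_i=\ker\nu\cap\nu^{20-2i}M\quad\text{and}\quad
Z_i\oplus Z_i'=\ker\nu^2\cap\nu^{20-2i}M.$$
For $z\in Z_i$ it follows that $f(z')-(fz)'\in Z_i$. Since $\nu$ is injective on
$W$, we also have $f(z'+\theta z)=(fz)'+\theta fz$. Thus
$f\theta z\equiv\theta fz$ modulo $Z_i$. So $f$ induces the same map on all five
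quotients $Z_{2j}/Z_{2j-2}=K^2$, and this map preserves all five lines. It is
therefore diagonal, with two equal entries commuting with $s$ and $t$. So $f$
commutes with $s$ and $t$ on $Z_1$.
\end{proof}

Let $P=k\ps{x,y,z,w_1,\dots,w_{d-2}}$, where $d\geq2$. Give $x,y,z$ weights
$(\alpha,\beta,1)$ equal to $(1,1,1)$, $(2,1,1)$ or $(3,2,1)$, and put
$n=\alpha+\beta+1$. Let $\fa_i\subseteq P$ be generated by the $w_j$ and the
monomials in $x,y,z$ of weight greater than $i$. The next proof uses Koszul matrix
factorizations \cite{BGS} with matrix coefficients, as do \cite{Bo,CL}.

\begin{prop}\label{cusp}
Let $0\neq f=g(x,y,z)+\sum w_jh_j$ with $h_j\in\fa_\alpha$. Assume that $g$ has
weighted order at least $n$, and let $g_n$ be its part of weight $n$. Assume that
$\gamma=g_n(u,v,1)$ lies in $J$, and that $\gamma\neq0$ if $\alpha>1$. Then
$R=P/(f)$ is wild.
\end{prop}

\begin{proof}
Let $S$ be $k[s,t]$, shrunk as needed. We first find a finite free
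$S\ps{z}$-module $N$ with commuting operators $U,V$ such that
\begin{itemize}
\item[(a)] $g(z^\alpha U,z^\beta V,z)$ is divisible by $z^{2\alpha+2}$;
\item[(b)] the $K[u,v]$-module $L=(N/zN)\otimes_SK$, on which $u,v$ act as $U,V$,
detects the parameters.
\end{itemize}
If $\alpha=1$, take $N=\cL_0\ps{z}$, where $\cL_0$ is a model of $L_0$ over $S$.

Let $\alpha>1$. Present $L_0$ over $\Lambda_0\otimes K$ by a matrix with entries
in $S[u,v]$, and add zero rows or columns to get a square matrix $\mathbf M$. Let
$\rho\in k[u,v]$ be a linear form not dividing $\gamma$. At each minimal prime of
$K\ps{u,v}/(\gamma)$ the powers of $\rho$ are distinct. So for some $j\geq3$ the
determinant of $\mathbf M+\rho^j\mathbf 1$ is a nonzerodivisor on that ring, and
hence on its subring $S\ps{u,v}/(\gamma)$. Let $N$ be the cokernel of this matrix
over $S\ps{u,v,z}/(\tilde g)$, where
$$\tilde g=z^{-n}g(z^\alpha u,z^\beta v,z)\equiv\gamma\pmod z.$$
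The matrix is injective modulo $z$, so $z$ is $N$-regular. Its cokernel over
$K\ps{u,v}/(\gamma)$ has finite length. After shrinking $S$, Nakayama's lemma
shows that $N/zN$ is killed by a power of $(u,v)$, and we may take it to be
$S$-free. So $N$ is finite and free over $S\ps{z}$. Let $U,V$ be multiplication by
$u,v$. The operator in (a) is zero. Since $L/JL$ has $L_0$ as a direct summand,
(b) follows from Lemma~\ref{detect}.

On the free $P_S$-module $P_S\otimes_{S\ps{z}}N$, where $P_S=S\ps{x,y,z,w}$, put
$\phi_1=x-z^\alpha U$ and $\phi_2=y-z^\beta V$. Taking divided differences of $g$
and using (a), we can write $f=\sum_{i=1}^m\phi_i\psi_i$ with commuting operators
such that $\psi_1\equiv0$ modulo $\fa_\beta$, while $\psi_2$ and all
$\phi_i,\psi_i$ with $i\geq3$ vanish modulo $\fa_\alpha$. Tensor with the exterior
algebra on $e_1,\dots,e_m$, and let $\iota_i$ denote the contractions. The
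operator $\sum(\phi_i\iota_i+\psi_i\,e_i\wedge)$ has square $f$. So the cokernel
$\cX$ of its component from odd to even degrees is a family of MCM $R$-modules.

Take $\Phi=-\otimes_PP/\fa_\alpha$. Modulo $\fa_\alpha$ the part of the
factorization involving only $e_1,e_2$ splits off. So $\Phi_S(\cX)\otimes K$ has a
direct summand $Y$, generated over $P/\fa_\alpha$ by two copies $L\epsilon$ and
$L\epsilon'$ of $L$, with relations
$$\phi_1l\,\epsilon=0,\qquad\phi_2l\,\epsilon+\psi_1l\,\epsilon'=0\qquad(l\in L).$$
Put $\bar Y=Y/\m Y=L\epsilon\oplus L\epsilon'$. Multiplication gives natural maps
$$x,z^\alpha\colon\bar Y\to Y,\qquad y,z^\beta\colon\bar Y\to Y/\fa_\beta Y.$$
On $L\epsilon$ we have $x=z^\alpha u$ and $y=z^\beta v$. The maps $z^\alpha$ and
$z^\beta$ are injective on $L\epsilon$, as one sees from the surjections
$Y/\fa_iY\to(N/z^{i+1}N)\otimes K$ that kill $\epsilon'$, for $i=\alpha,\beta$.
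Finally, $L\epsilon'$ generates a free summand of $Y/\fa_\beta Y$ over
$P/\fa_\beta$, a ring in which $y$ and $z^\beta$ are linearly independent. Hence
$$L\epsilon=\{m\in\bar Y:\ ym\in z^\beta\bar Y\}.$$
So every $P$-endomorphism of $Y$ preserves $L\epsilon$ and commutes there with $u$
and $v$. By (b) and Lemma~\ref{detect}, $\Phi_S(\cX)\otimes K$ detects the
parameters. Proposition~\ref{criterion} applies.
\end{proof}

\begin{thm}\label{hyper}
Let $R$ be a singular hypersurface of dimension $d\geq2$. If $R$ is not of one of
the forms \textup{(1)--(3)} in the Main Theorem, then $R$ is wild.
\end{thm}

\begin{proof}
By the splitting lemma, the equation of $R$ is the sum of a series $h$ of order at
least three in $c$ variables and the squares of the remaining variables. Let $h_i$
be the form of degree $i$ in $h$. The normal forms quoted below are classical; see
\cite{AGV} for isolated singularities and \cite{LR} for the list including
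infinite indices.

If $c\leq1$, then $R$ is of type $A_n$ with $n\leq\infty$.

Let $c=2$, and put $g=x^2+h(y,z)$. If $h_3$ is nonzero and not a cube, then $g$ is
$D_n$ with $n\leq\infty$. If $h_3$ is a nonzero cube, we may take
$h=y^3+a(z)y+b(z)$. When $\ord a=3$ or $\ord b\leq5$, this is $E_6$, $E_7$ or
$E_8$. Otherwise, when $\ord a=4$ or $\ord b=6$, it is $T_{2,3,r}$ with
$6\leq r\leq\infty$. In the remaining case Proposition~\ref{cusp} applies with
weights $(3,2,1)$ and $\gamma=u^2+v^3$. Now let $h_3=0$. If $h_4$ is not divisible
by the cube of a linear form, then $g$ is $T_{2,q,r}$ with
$4\leq q\leq r\leq\infty$. Otherwise we may assume that $y^3$ divides $h_4$, and
Proposition~\ref{cusp} applies with weights $(2,1,1)$.

Let $c=3$. If $h_3$ defines a plane cubic with at most nodes, then $h$ is $T_{pqr}$
with $3\leq p\leq q\leq r\leq\infty$. Otherwise $h_3(u,v,1)\in J$ in suitable
linear coordinates, and Proposition~\ref{cusp} applies with weights $(1,1,1)$.

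Let $c\geq4$. It suffices to find a three-dimensional subspace on which
$h_3(u,v,1)\in J$. For then Proposition~\ref{cusp} applies with weights $(1,1,1)$,
since $\fa_1$ contains all series of order at least two. Restrict $h_3$ to four
variables, and choose a point of $\mathbb P^3$ where this cubic and its Hessian
determinant both vanish. Taking that point as $(0:0:0:1)$, write the cubic as
$z^2q_1+zq_2+q_3$, with $q_i$ a form of degree $i$ in three variables. If
$q_1\neq0$, the vanishing of the Hessian says that $q_2$ is degenerate on
$\ker q_1$. If $q_1=0$, choose any two-dimensional subspace on which $q_2$ is
degenerate. In either case we have a two-dimensional subspace on which $q_1$
vanishes and $q_2$ is a multiple of a square. Adding the $z$-axis gives the
subspace required.
\end{proof}

\section{Connections with finite and bounded type}\label{sec:bt}

We first combine our results with the known classifications.

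\begin{proof}[Proof of the Main Theorem]
By Theorems~\ref{mult} and \ref{hyper}, a ring outside the list is wild. The
assertions about the type in (1) and (2) are proved in \cite{Kn,BGS}. The surfaces
defined by the series in (3) are simple elliptic singularities, cusps and
degenerate cusps. By \cite{Ka}, \cite{DGK} and \cite{BD} respectively, their
indecomposable MCM modules consist of a countable set together with countably many
one-parameter families, and nonconstant families occur in arbitrarily large
multiplicity.

These properties pass to the rings in (3), with direct summands of members allowed,
by Kn\"orrer's theorem \cite{Kn}. Indeed, let $R^\sharp$ be obtained from a
hypersurface $R$ by adding a square $w^2$. Then every MCM $R^\sharp$-module $M$
without free summands is a summand of the first $R^\sharp$-syzygy of $M/wM$, and
every MCM $R$-module without free summands is a summand of the reduction modulo $w$
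of its first $R^\sharp$-syzygy.

It remains to see that no ring in the list is wild. Suppose that one is. Applying
the definition to the quiver with three parallel arrows gives a family $X_\sigma$,
$\sigma\in k^2$, of pairwise non-isomorphic indecomposables. Each is a summand of a
member $Y_\tau$ of one of countably many families over curves. For each of these
families and each $n$, the pairs $(\sigma,\tau)$ for which $X_\sigma/\m^nX_\sigma$
is a summand of $Y_\tau/\m^nY_\tau$ form a constructible set. All these sets are
defined over one countable subfield $k_0$. Choose $\sigma$ of transcendence degree
two over $k_0$, and $\tau$ such that $X_\sigma$ is a summand of $Y_\tau$. Then
$\sigma$ has infinitely many conjugates $\sigma'$ over $k_0(\tau)$, and each
$X_{\sigma'}$ is a summand of $Y_\tau$ modulo every power of $\m$. By Guralnick's
theorem \cite{Gu}, each is then a summand of $Y_\tau$. This contradicts
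Krull--Schmidt.
\end{proof}

Recall that $R$ has \emph{bounded} CM type if the multiplicities of its
indecomposable MCM modules are bounded. It has \emph{strongly unbounded} type if
there are infinitely many multiplicities each attained by infinitely many
indecomposables. The second Brauer--Thrall conjecture for MCM modules says that,
over an infinite residue field, one of the two always holds. The survey \cite{LW}
describes the cases of curves and of isolated hypersurface singularities.

\begin{cor}\label{bt}
Assume that $d\geq4$, or that $d=3$ and $R$ is Gorenstein. Then $R$ has bounded CM
type if and only if it is regular or of form \textup{(1)} or \textup{(2)} in the
Main Theorem. Otherwise it has strongly unbounded type. In particular, the second
Brauer--Thrall conjecture holds for $R$.
\end{cor}

\begin{proof}
The rings in (1) and (2) have bounded type; see \cite[Section~3]{LW}. Those in (3)
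have strongly unbounded type by the facts recalled in the last proof. If $R$ is
wild, apply the definition to the Kronecker quiver. It has infinitely many
indecomposables of each dimension vector $(n,n)$, and by exactness their images all
have multiplicity $nb$ for one fixed $b>0$.
\end{proof}

The Main Theorem also marks the reach of the construction in \cite{Le}. For
singular $R$ with $d\geq4$, an additive generator for the MCM modules exists only
over the simple hypersurfaces, and every non-Gorenstein ring is wild. Dimension
three behaves differently.

\begin{eg}
The completed cones over the cubic scroll in $\mathbb P^4$ and the Veronese surface
in $\mathbb P^5$ have $d=3$ and multiplicities $3$ and $4$, and they have finite CM
type \cite{AR}. So the bound on $d$ in Theorem~\ref{mult}(1) is sharp. The proof of
Proposition~\ref{depth} shows where they escape. Both surfaces carry a net of
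conics defining a birational map, and for $n=2$ the inequality $2^n\geq e^{n-1}$
allows exactly the extra values $e=3$ and $e=4$.
\end{eg}

We have not classified the non-Gorenstein threefolds that are not wild.
Theorem~\ref{mult}(2) restricts them severely, but the quartic surface scrolls are
tame in the graded sense \cite{FM}, which suggests that the list is longer than the
two rings above. We do not know whether every ring satisfying the conclusion of
Theorem~\ref{mult}(2) is of countable, tame or wild type.

\begin{thebibliography}{99}

\bibitem{AGV} V.~I. Arnold, S.~M. Gusein-Zade, and A.~N. Varchenko,
\emph{Singularities of differentiable maps, Vol.~I}, Birkh\"auser, 1985.

\bibitem{AV} M.~Artin and J.-L. Verdier, \emph{Reflexive modules over rational
double points}, Math. Ann. \textbf{270} (1985), 79--82.

\bibitem{AR} M.~Auslander and I.~Reiten, \emph{The Cohen--Macaulay type of
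Cohen--Macaulay rings}, Adv. Math. \textbf{73} (1989), 1--23.

\bibitem{Bo} V.~V. Bondarenko, \emph{On classification of CM modules over
hypersurface singularities}, Algebra Discrete Math. (2007).

\bibitem{BGS} R.-O. Buchweitz, G.-M. Greuel, and F.-O. Schreyer,
\emph{Cohen--Macaulay modules on hypersurface singularities II}, Invent. Math.
\textbf{88} (1987), 165--182.

\bibitem{BD} I.~Burban and Yu.~Drozd, \emph{Maximal Cohen--Macaulay modules over
non-isolated surface singularities and matrix problems}, Mem. Amer. Math. Soc.
\textbf{248} (2017), no.~1178.

\bibitem{CL} A.~Crabbe and G.~J. Leuschke, \emph{Wild hypersurfaces}, J. Pure Appl.
Algebra \textbf{215} (2011), 2884--2891.

\bibitem{CB} W.~Crawley-Boevey, \emph{Modules of finite length over their
endomorphism rings}, Representations of algebras and related topics, London Math.
Soc. Lecture Note Ser. 168, 1992, 127--184.

\bibitem{Dr} Yu.~A. Drozd, \emph{Representations of commutative algebras}, Funct.
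Anal. Appl. \textbf{6} (1972), 286--288.

\bibitem{DG92} Yu.~A. Drozd and G.-M. Greuel, \emph{Tame-wild dichotomy for
Cohen--Macaulay modules}, Math. Ann. \textbf{294} (1992), 387--394.

\bibitem{DG93} Yu.~A. Drozd and G.-M. Greuel, \emph{Cohen--Macaulay module type},
Compositio Math. \textbf{89} (1993), 315--338.

\bibitem{DGK} Yu.~A. Drozd, G.-M. Greuel, and I.~Kashuba, \emph{On Cohen--Macaulay
modules on surface singularities}, Mosc. Math. J. \textbf{3} (2003), 397--418.

\bibitem{EH} D.~Eisenbud and J.~Herzog, \emph{The classification of homogeneous
Cohen--Macaulay rings of finite representation type}, Math. Ann. \textbf{280}
(1988), 347--352.

\bibitem{FM} D.~Faenzi and F.~Malaspina, \emph{Surfaces of minimal degree of tame
representation type and mutations of Cohen--Macaulay modules}, Adv. Math.
\textbf{310} (2017), 663--695.

\bibitem{FP} D.~Faenzi and J.~Pons-Llopis, \emph{The Cohen--Macaulay representation
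type of projective arithmetically Cohen--Macaulay varieties}, \'Epijournal G\'eom.
Alg\'ebrique \textbf{5} (2021), Article~8.

\bibitem{FR} J.~Fern\'andez de Bobadilla and A.~Romano Vel\'azquez, \emph{Reflexive
modules on normal Gorenstein Stein surfaces, their deformations and moduli},
arXiv:1812.06543.

\bibitem{Fu} W.~Fulton, \emph{Intersection theory}, second ed., Springer, 1998.

\bibitem{Gu} R.~M. Guralnick, \emph{Lifting homomorphisms of modules}, Illinois J.
Math. \textbf{29} (1985), 153--156.

\bibitem{HL} C.~Huneke and G.~J. Leuschke, \emph{Local rings of countable
Cohen--Macaulay type}, Proc. Amer. Math. Soc. \textbf{131} (2003), 3003--3007.

\bibitem{Ka} C.~P. Kahn, \emph{Reflexive modules on minimally elliptic
singularities}, Math. Ann. \textbf{285} (1989), 141--160.

\bibitem{Kn} H.~Kn\"orrer, \emph{Cohen--Macaulay modules on hypersurface
singularities I}, Invent. Math. \textbf{88} (1987), 153--164.

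\bibitem{La} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer,
2004.

\bibitem{Le} G.~J. Leuschke, \emph{Endomorphism rings of finite global dimension},
Canad. J. Math. \textbf{59} (2007), 332--342.

\bibitem{LW} G.~J. Leuschke and R.~Wiegand, \emph{Brauer--Thrall theory for maximal
Cohen--Macaulay modules}, arXiv:1211.3172.

\bibitem{LR} W.~Liu and S.~Rollenske, \emph{Two-dimensional semi-log-canonical
hypersurfaces}, Matematiche (Catania) \textbf{67} (2012), 185--202.

\end{thebibliography}

\end{document}
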